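\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
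\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}

\title{Projective K-moduli spaces for adjoint Fano foliated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K-semistable adjoint Fano foliated structures with fixed numerical invariants form an Artin stack of finite type, which is $\Theta$-reductive and $S$-complete and has a projective good moduli space with ample CM line bundle. The dimension and rank are arbitrary, and the foliations need not be algebraically integrable. The main tool is a comparison between adjoint foliated structures and ordinary log pairs, proved by pluripotential theory along the leaves. Two examples show that boundary divisors and transcendental leaves must both be allowed.
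\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

K-semistable log Fano pairs with fixed numerical invariants form a stack of finite type with a projective good moduli space; see \cite{Xu25}. This paper proves the same for \emph{adjoint Fano foliated structures} $(X,\F,B,t)$. Here $\F$ is a foliation on a normal projective variety $X$, $B$ is an effective $\Q$-divisor, $t\in[0,1)\cap\Q$, and
\[
L=-\bigl((1-t)K_X+tK_\F+B\bigr)
\]
is ample.

For $B=0$ and $\F$ algebraically integrable, Papazachariou \cite{Pap26a} introduced K-stability and proved a valuative criterion and boundedness. Question 1.2 of that paper asks for a reduced moduli stack of finite type with a projective good moduli space. The sequel \cite[Theorems 1.1 and 1.2]{Pap26b} treats the valuative criteria of $\Theta$-reductivity and $S$-completeness over DVRs essentially of finite type. Openness of K-semistability, the existence of the stack, properness and projectivity remained open. Our main result is the following.

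\begin{theorem}[See Theorems \ref{open}, \ref{criteria}, \ref{proper} and \ref{ample}]\label{main}
Fix $0\le p\le n$, $t\in[0,1)\cap\Q$, $V>0$ and a positive integer $d$ with $dt\in\Z$. Consider the K-semistable adjoint Fano foliated structures $(X,\F,B,t)$ over $\C$ with $\dim X=n$, $\F$ an arbitrary foliation of rank $p$, $L^n=V$ and $dB$ integral.
\begin{enumerate}
\item They are parametrised by a reduced Artin stack $\M$ of finite type with affine diagonal.
\item The stack $\M$ is $\Theta$-reductive and $S$-complete with respect to all DVRs.
\item It has a projective good moduli space $M$, whose closed points are the K-polystable structures. The CM line bundle descends to an ample $\Q$-line bundle on $M$.
\end{enumerate}
\end{theorem}

In particular, the uniqueness of K-polystable degenerations and the reductivity of their automorphism groups, considered in \cite{Pap26b}, hold for arbitrary foliations.

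The setting is wider than that of \cite{Pap26a,Pap26b} in two respects, and both changes are forced. First, the algebraically integrable structures need not form a constructible subset of $\M$ (Example \ref{ex1}). Mascharak and Vassiliadis \cite{MV26} have also pointed out that algebraic integrability behaves badly in families. Second, the limit of a foliation can fail to be saturated, and the defect is a boundary. Example \ref{ex2} shows that this happens at the closed point of $\Theta_R$. Thus the conclusion of \cite[Theorem 1.1]{Pap26b} can hold only if the new fibre is allowed a boundary.

The arguments of \cite{Pap26a,Pap26b} use the minimal model program for algebraically integrable structures \cite{CHL25}. We replace it by the following comparison, in which $A$ is the log discrepancy of the adjoint structure.

\begin{theorem}[See Theorem \ref{compare}]\label{compare-intro}
Let $(X,\F,B,t)$ be a log canonical adjoint Fano foliated structure, $Y\to X$ a resolution, $E_1,\dots,E_k$ divisors over $X$, and $\eps>0$. There is a $\Q$-divisor $\Delta\ge B$ with $K_X+\Delta\sim_\Q0$ such that
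\[
A_{X,\Delta}\ge A-\eps A_Y\qquad\text{and}\qquad A_{X,\Delta}(E_i)\le \frac{A(E_i)}{1-t}.
\]
\end{theorem}

The Fano type property, which follows when $A\ge\eps_0A_Y$ for some $\eps_0>0$, was proved for algebraically integrable foliations in \cite{CHL25} and for corank one foliations on threefolds in \cite{MV26}. We deduce Theorem \ref{compare-intro} from a bound on the poles of a closed form by those of a volume form. That bound is modelled on the extension theorem of Kebekus and Schnell \cite{KS21}, but it applies to rings not known to be finitely generated. Its proof uses jets along leaves, as in the algebraicity criteria of \cite{Bos01}.

The comparison also gives inversion of adjunction along fibres (Theorem \ref{ioa}) and optimal degenerations (Theorem \ref{optimal}). With these tools we follow \cite{BLX22} for openness, \cite{BX19,ABHLX20,BLZ22} for degenerations, \cite{LXZ22} for finite generation, and \cite{CoP21,XZ20} for positivity. Properness is reduced to the case of log Fano pairs by varying $t$ and crossing walls with geometric invariant theory, in the spirit of \cite{ADL24}.

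\subsection*{Structure of the paper}
Sections \ref{s:prelim} and \ref{s:fam} set up discrepancies, stability and families. Section \ref{s:poles} contains the analytic argument, Section \ref{s:comp} the comparison with log pairs, and Section \ref{s:ioa} inversion of adjunction. Theorem \ref{main} is proved in Sections \ref{s:open}--\ref{s:proj}. The examples are in Section \ref{s:ex}.

\section{Preliminaries}\label{s:prelim}

We work with complex varieties and their localisations. Geometric fibres over other fields are treated by the Lefschetz principle. Unless we say otherwise, a \emph{valuation} is a positive rational multiple of $\ord_E$, for a divisor $E$ over the variety in question.

\subsection{Adjoint foliated structures and log discrepancies}
Let $u=c\ord_E$, with $E$ a divisor on a smooth model $Y$. For a rational tensor $\varphi$, the \emph{logarithmic order} $\lo_u\varphi$ is $c$ times its order along $E$ as a section of the corresponding tensor bundle of $\Omega_Y(\log E)$. Neither exterior differentiation nor pullback by a dominant map decreases the logarithmic order of a form.

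Let $\F$ be a foliation of rank $p$ on a normal variety $X$ of dimension $n$. Choose a rational $n$-form $\eta\neq0$ and a decomposable rational $(n-p)$-form $\omega$ with kernel $\F$. Put $K_X=\dv\eta$ and $N=-\dv\omega$, so that $K_\F=K_X+N$. A \emph{structure} is a tuple $\fA=(X,\F,B,t)$ with $t\in[0,1)\cap\Q$ such that $L=-(K_X+tN+B)$ is $\Q$-Cartier. The $\Q$-divisor $B$ is effective unless stated otherwise. The log discrepancy is
\[
A(u)=\lo_u\eta-t\lo_u\omega+u(L).
\]
When $K_X$ and $K_\F$ are $\Q$-Cartier, this is the usual $(1-t)A_X(u)+tA_{X,\F}(u)-u(B)$. It is piecewise linear on cones of monomial valuations, and affine in $(t,B)$. We write $\fA+D$ for the structure with boundary $B+D$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item On a resolution $Y$ of $X$ there is an effective divisor $Z$ with $(1-t)A_Y(u)-u(Z)\le A(u)\le A_Y(u)+u(Z)$ for all $u$.
\item Let $w$ be a valuation of $\C(X)(x_1,\dots,x_k)$ with restriction $u$, possibly trivial. Put $\eta'=\eta\wedge\bigwedge_i d\log x_i$ and $\omega'=\omega\wedge d\log x_1+\beta$, where $\beta$ is pulled back from $X$. Then
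\[
\lo_w\eta'-t\lo_w\omega'\ge\lo_u\eta-t\lo_u\omega .
\]
Equality holds if $\beta=0$ and $w$ is a Gauss extension of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Regular forms have nonnegative logarithmic order, which gives the upper bound. For the lower bound write $\omega\wedge d\log f_1\wedge\dots\wedge d\log f_p=f\eta$ with $f\ne0$. Then $\lo_u\omega\le\lo_u\eta+u(f)$.

(2) There is a product $\gamma$ of $p$ one-forms, logarithmic at $u$, such that $\omega\wedge\gamma=f\eta$ and $u(f)=\lo_u\omega-\lo_u\eta$. Then $\omega'\wedge\gamma\wedge\bigwedge_{i>1}d\log x_i=\pm f\eta'$, so $\lo_w\omega'\le u(f)+\lo_w\eta'$. Combine this with $\lo_w\eta'\ge\lo_u\eta$. For a Gauss extension, a basis of logarithmic forms at $u$ and the $d\log x_i$ form such a basis at $w$.
\end{proof}

We call $\fA$ \emph{lc} if $A\ge0$, \emph{klt} if $A>0$, and \emph{uniformly klt} if $A\ge\eps A_Y$ for some $\eps>0$. By Lemma \ref{basic}(1), the last condition means that every effective divisor on $Y$ has positive lc threshold. So it does not depend on $Y$.

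\begin{lemma}\label{approx}
Let $\fb_\bullet$ be the base ideals of a nonzero graded linear series on a smooth variety $Y$, and let $\eps>0$. For $m$ sufficiently divisible and a general member $D_m$ in degree $m$,
\[
\tfrac1m u(\fb_m)\le\tfrac1m u(D_m)\le u(\fb_\bullet)+\eps A_Y(u)\qquad\text{for all }u.
\]
\end{lemma}

\begin{proof}
Fix $k\ge2/\eps$. For $m$ sufficiently divisible, $\mathcal J(\fb_m^{k/m})=\mathcal J(\fb_\bullet^k)$. The value of $u$ on this ideal exceeds $\frac km u(\fb_m)-A_Y(u)$, and is at most $ku(\fb_\bullet)$ by subadditivity. On a log resolution of $\fb_m$ the moving part of $D_m$ is smooth, so its value is at most $A_Y(u)$.
\end{proof}

In particular, if $\fA$ is uniformly klt and $L$ is ample, a general $\Gamma\in|L|_\Q$ of large degree satisfies $u(\Gamma)\le\eps A(u)$ for all $u$.

\subsection{K-stability}
Let $X$ be projective and $L$ ample. An \emph{$m$-basis type divisor} is $1/m$ times the average of the divisors of a basis of $H^0(mL)$. Here and below $m$ is sufficiently divisible. Let $S_m(u)$ be the maximal value of $u$ on such divisors, and $\tau(u)$ its supremum on $|L|_\Q$. By \cite{BJ20}:
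\begin{itemize}
\item $S_m(u)$ converges to $S(u)=(L^n)^{-1}\int_0^\infty\vol(L-xu)\,dx$;
\item $S\le\tau\le(n+1)S$, and $\tau/A_Y$ is bounded;
\item for $m\ge m_0(\eps)$ we have $S_m\le(1+\eps)S$ on all valuations, and more generally on all nonnegative linearly bounded multiplicative filtrations.
\end{itemize}

\begin{definition}
Put $\delta(\fA)=\inf_uA(u)/S(u)$. We call $\fA$ \emph{K-semistable} if $\delta(\fA)\ge1$.
\end{definition}

For $B=0$ and $\F$ algebraically integrable this is $t$-K-semistability, by \cite[Theorem 1.4]{Pap26a}. Note that $\delta(\fA)>0$ if and only if $\fA$ is uniformly klt.

\section{Families}\label{s:fam}

Let $r$ be a positive integer with $rt\in\Z$ and $rL$ Cartier. Let $\xi$ be the $p$-vector field whose contraction with $\eta$ is $\omega$. Then $\sigma=\xi^{rt}\otimes\eta^{-r(1-t)}$ is a tensor with values in $\cO(-rL)$ and with divisor $rB$. It determines the structure, except that $\F$ is forgotten when $t=0$.

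\begin{definition}\label{family}
A \emph{family} over a reduced scheme $\Sigma$ consists of a flat projective morphism $\X\to\Sigma$ with normal connected geometric fibres of dimension $n$, a relatively ample line bundle $\cL$, and a homomorphism
\[
\sigma\colon\Sym^{rt}\Omega^p_{\X/\Sigma}\otimes(\Omega^n_{\X/\Sigma})^{\otimes r(1-t)}\longrightarrow\cL^{-1}
\]
whose restriction to each geometric fibre is the tensor of a structure.
\end{definition}

We write $L=\frac1r\cL$, and replace $r$ by a multiple when convenient. It is enough to give $\sigma$ on the relative smooth locus. Over a smooth base, $\sigma$ defines a structure on $\X$ with $\F$ tangent to the fibres.

Over a curve, the boundary of a fibre $X_0$ is $B|_{X_0}+tZ$, where $Z$ is the zero divisor on $X_0$ of a local generator of $\det\F$. Hence, if $dt\in\Z$, integrality of $dB$ is a closed condition on the fibres. Among tensors that are nonzero on each fibre, being the tensor of a structure is also a closed condition.

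Suppose that $\Sigma$ is smooth, with a normal crossing divisor having the point $0$ as a stratum, and let $\partial\X$ be the preimage of this divisor. We write $\cA$ for the log discrepancy of $(\X,\F,B+(1-t)\partial\X,t)$. Thus $\cA(u)=-\frac1r\lo_u\sigma$, computed with the relative logarithmic tangent bundle.

\begin{lemma}\label{transfer}
Let $u$ be a valuation on the fibre $X_0$, with log discrepancy $A(u)$. There are valuations $u_\eps$ on $\X$ with $\cA(u_\eps)=\eps A(u)$ for small rational $\eps>0$. For any given ideal $\fa$ not vanishing on $X_0$, we have $u_\eps(\fa)=\eps u(\fa|_{X_0})$ for small $\eps$.
\end{lemma}

\begin{proof}
Compose the order of vanishing along $X_0$ with $u$. The resulting rank two valuation is monomial on some model; let $u_\eps$ have weights $(1,\eps)$ there. The assertion on ideals follows. Lift functions $f_1,\dots,f_n$ from $X_0$ whose logarithmic differentials form a basis at $u$. They form a relative basis at $u_\eps$ for small $\eps$. So both discrepancies are computed by the same finitely many coefficients of $\sigma$.
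\end{proof}

Now let $R$ be $\C$, or the local ring of a closed point on a smooth curve, with uniformiser $\pi$. Let
\begin{equation}\label{bases}
\Sigma=\Spec R[s]\qquad\text{or}\qquad\Sigma=\Spec R[s,s']/(ss'-\pi).
\end{equation}
Their quotients by $\Gm$ are $\Theta_R$ and $\mathrm{ST}_R$. An equivariant family $\cZ$ over $\Sigma$, or over its punctured version when $\dim\Sigma=2$, equals $\X\times\Gm$ over $\{s\ne0\}$. The divisor $Z_s=\{s=0\}$ is the Gauss extension of a valuation $v$ on $\X$, possibly trivial. It has log discrepancy zero. So Lemma \ref{basic}(2) shows that a section $f\in H^0(\X,mL)$, regarded as a rational section on $\cZ$, satisfies
\begin{equation}\label{order}
\ord_{Z_s}(f)=v(f)-m\cA(v).
\end{equation}

For $R=\C$ we call $\cZ$ a \emph{special degeneration} and put $\Fut=A(v)-S(v)$. By \eqref{order}, this is minus the normalised asymptotic mean weight on the section ring of the central fibre. It therefore changes sign when the action on that fibre is inverted. Applying this to product degenerations shows that $\Fut=0$ if the central fibre is K-semistable.

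\begin{definition}
A K-semistable structure is \emph{K-polystable} if it is isomorphic to every K-semistable central fibre of its special degenerations.
\end{definition}

\section{Poles of closed forms}\label{s:poles}

Let $Y$ be a smooth projective variety of dimension $p+q$, with $p,q>0$. Let $D$ be an effective divisor and $U=Y\setminus\Supp D$. Let $\Omega\ne0$ be a closed decomposable rational $q$-form, and $\nu\neq0$ a rational $r$-canonical form, with
\[
\dv\nu\le r\dv\Omega\quad\text{on }U.
\]
Let $\cR_0\subset\cO(U)$ be a finitely generated subalgebra and $0\neq g\in\cR_0$. Assume that $U^\circ=\{g\ne0\}\subset U$ maps isomorphically to $\Spec\cR_0[1/g]$, and that $\Omega$ and $\nu$ have neither zeros nor poles on $U^\circ$. Put
\[
\Psi(u)=\sup\{-u(f)/m: m\geq1,\ 0\ne f\in H^0(mD)\}\ge0 .
\]

\begin{theorem}\label{poles}
Let $\theta'>\theta>0$. Suppose that $\frac1r\lo_u\nu+\theta u(g)\ge0$ for every valuation $u$ that is nonnegative on $\cR_0$. Then there is a constant $C$ with
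\[
\lo_u\Omega+\theta'u(g)+C\Psi(u)\ge0\qquad\text{for every valuation }u.
\]
\end{theorem}

Sections of a multiple of $D$ embed $U^\circ$. So $D$ is big and $U^\circ$ misses its augmented base locus \cite[Theorem A]{BCL14}. We write metrics on $\cO(D)$ as weight functions on $U$.

Fix a small ball $\mathbb B\Subset U^\circ$ and a smooth metric $\phi$ such that every psh metric bounded above by $\phi$ on $\mathbb B$ is bounded above by $\phi$ on $Y$. To obtain $\phi$, subtract a large bump function from any smooth metric and use the compactness of normalised psh metrics. Let $\Phi$ be the largest psh metric with $\Phi\le\phi$. It has minimal singularities, and it is $C^{1,1}$ on $U^\circ$ by \cite[Theorem 3.4]{Ber09}.

We need to insert a pole into $\Phi$ along a leaf, with very little loss of positivity.

\begin{lemma}\label{glue}
Let $Q$ be continuous and psh near $0\in\C^p\times\C^q$, with $Q(z',0)=|z'|^2+o(|z'|^2)$. Fix $\eps>0$. For all small $\kappa>0$, with $\rho=16\sqrt\kappa$, there are $\rho'',\eps'>0$ and a function $\widetilde Q\le Q$, equal to $Q$ outside a compact set, such that:
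\begin{enumerate}
\item $dd^c\widetilde Q\ge-\eps\kappa\,dd^c|z|^2$;
\item $\widetilde Q\le\max\{4\kappa\log|z'|^2,\eps'\log|z''|^2\}+O(1)$ near $0$;
\item on $P=\{|z'|\le\rho,\ |z''|\le\rho''\}$ we have $|Q|\le C\kappa$, and $\widetilde Q\ge-C\kappa$ on $P\setminus\frac12P$, for an absolute constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=1/400$. Choose $\rho_*$ such that $|Q(z',0)-|z'|^2|\le\frac\beta2|z'|^2$ for $|z'|\le\rho_*$. Let $\rho_j=2^j\rho$ for $0\le j\le J$, where $\rho_*/4<\rho_J\le\rho_*/2$. Choose $\rho''<\rho$ so that $|Q-|z'|^2|\le\beta\rho_j^2$ when $|z'|\le\rho_j$ and $|z''|\le\rho''$. We work in the tube $|z''|\le\rho''$. Put
\[
\ell_j=\rho_j^2\bigl(\tfrac12+\tfrac12\log(2|z'|^2/\rho_j^2)+2\beta\bigr).
\]
Then $\ell_j>Q$ on $|z'|^2=\rho_j^2/2$, and $\ell_j<Q$ on $|z'|=\rho_j$. Let $Q_j$ equal $\ell_j$ inside the first sphere, $\max\{\ell_j,Q\}$ between the spheres, and $Q$ outside the second. It is psh and satisfies
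\[
Q_j-Q\le3\beta\rho_j^2,\qquad Q_j-Q\le-\rho_j^2/16\ \text{ for }|z'|\le\rho_j/2 .
\]
The convex combination $Q'=Q+\sum_j32^{-j-1}(Q_j-Q)$ is psh. Since $3\beta<1/128$, the positive part of each summand is cancelled by the next summand. Only the last one remains, so $Q'-Q\le32^{-J}\rho_*^2=O(\rho^5)$.

Subtract from $Q'$ an $O(\rho^5)$ multiple of a fixed cutoff function in $z'$. This gives $Q''\le Q$, equal to $Q$ near $|z'|=\rho_*$, with $dd^cQ''\ge-O(\rho^5)\,dd^c|z|^2$. Let $\lambda(z'')\le0$ have a pole $\log|z''|^2$ at $0$, be smooth elsewhere, and vanish for $|z''|\ge\rho''/2$. Put $\widetilde Q=\max\{Q'',Q+\eps'\lambda\}$ in the tube and $\widetilde Q=Q$ outside.

Property (1) holds for $\kappa$, and then $\eps'$, small. The coefficient of $\log|z'|^2$ in $Q''$ is at least $\rho^2/64=4\kappa$, which gives (2). For $|z'|\ge\rho/2$ we have $Q_j-Q\ge-C(1+j)\rho_j^2$, and summing gives (3).
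\end{proof}

Let $T=i^{q^2}\Omega\wedge\overline\Omega$, a closed positive form on $U^\circ$. Choose an integer $a\ge0$ with $\frac1r\dv\nu-\dv\Omega\le aD$.

\begin{proposition}\label{wronskian}
There is a constant $C$ with $T\wedge(dd^c\Phi)^p\le Ce^{a\Phi}|\nu|^{2/r}$ on $U^\circ$.
\end{proposition}

\begin{proof}
Locally on $U^\circ$ there are coordinates $(z',z'')$ with $\Omega=dz''_1\wedge\dots\wedge dz''_q$. Write $\nu=(h\,dz'\wedge dz'')^r$. Fix a small rational $\kappa>0$ and let $k=\kappa m$, with $m$ large and divisible. Put $M=\binom{k+p}p$ and $e=Mk/(p+1)$, so that $\sum_{|\alpha|\le k}|\alpha|=pe$. For $f_1,\dots,f_M\in H^0(mD)$ set
\[
W=h^{-e}\det\bigl(\partial_{z'}^\alpha f_j/\alpha!\bigr)_{|\alpha|\le k,\ j\le M}.
\]
Under a change of leaf coordinates the determinant transforms by the $e$-th power of the Jacobian. Multiplying all $f_j$ by a function $f$ multiplies it by $f^M$. The foliation $\ker\Omega$ is regular in codimension one. Hence $W$ is a global element of $H^0((Mm+ae)D)$.

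In the estimates below, $C$ is independent of $m$, $\kappa$ and the point considered.

\emph{Upper bound.} Suppose that $|f_j|^2\le e^{m\phi}$ on a fixed neighbourhood of $\overline{\mathbb B}$. At a point of $\mathbb B$, divide the $f_j$ by the exponential of a common affine function that absorbs the first order Taylor polynomial of $m\phi$. Cauchy's estimate on a polydisc of radius $\sqrt\kappa$ bounds the squared entries in row $\alpha$ by $\kappa^{-|\alpha|}e^{Ck}$. Also $\log M!\le CMk$. Thus the inequality
\begin{equation}\label{upper}
\log|W|^2\le(Mm+ae)\Phi+pe\log(1/\kappa)+CMk
\end{equation}
holds on $\mathbb B$ with $\phi$ in place of $\Phi$. By the choice of $\phi$ and $\Phi$, it holds everywhere as written.

\emph{Lower bound.} Let $x\in U^\circ$ be a point at which $\Phi$ has a second order Taylor expansion, with positive definite complex Hessian along the leaf. Centre the coordinates at $x$ so that $\Phi=2\operatorname{Re}H(z')+Q$, with $H$ a polynomial and $Q$ as in Lemma \ref{glue}. At $x$, the form $T\wedge(dd^c\Phi)^p$ is a universal constant times $|h(x)|^{-2}|\nu|^{2/r}$.

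Let $\Phi_0\le\Phi$ be a metric on $\cO(D)$, smooth on $U^\circ$, whose curvature dominates a K\"ahler form $\omega_0$. Choose $\eps>0$ with $2\eps(\Phi-\Phi_0)\le1$ near $x$. Lemma \ref{glue} gives a modification $\widetilde\Phi=2\operatorname{Re}H+\widetilde Q$ of $\Phi$ with curvature at least $-\eps\kappa\omega_0$. The metric
\[
\Phi_1=(1-2\eps\kappa)\widetilde\Phi+2\eps\kappa\Phi_0\le\phi
\]
has curvature at least $\eps\kappa\omega_0$. It satisfies $\Phi_1\ge2\operatorname{Re}H-C\kappa$ on $P\setminus\frac12P$.

Let $\chi$ be a cutoff function supported in $P$ and equal to $1$ on $\frac12P$. For $|\alpha|\le k$, correct $\chi z'^\alpha e^{mH}$ to a section $f_\alpha\in H^0(mD)$ by H\"ormander's theorem with weight $m\Phi_1$. Then $\int|f_\alpha|^2e^{-m\phi}\le\kappa^{|\alpha|}e^{Ck}$, up to a factor independent of $m$. For large $m$, that factor and the polynomial loss in the mean value inequality are at most $e^k$. Hence $|f_\alpha|^2\le\kappa^{|\alpha|}e^{Ck}e^{m\phi}$ near $\overline{\mathbb B}$.

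The monomial $z'^\alpha$ is square integrable for the weight $\max\{b'\log|z'|^2,b''\log|z''|^2\}$ only if $(|\alpha|+p)/b'+q/b''>1$. By Lemma \ref{glue}(2), for large $m$ the correction therefore vanishes to order greater than $k$ on the leaf through $x$. So the jet matrix of the $e^{-mH}f_\alpha$ at $x$ is the identity. Rescaling the $f_\alpha$ to satisfy the hypothesis of \eqref{upper}, we obtain
\[
\log|W(x)|^2\ge Mm\Phi(x)-e\log|h(x)|^2+pe\log(1/\kappa)-CMk .
\]
Comparison with \eqref{upper} gives $|h(x)|^{-2}\le Ce^{a\Phi(x)}$. This proves the inequality almost everywhere, which suffices because $\Phi$ is $C^{1,1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poles}]
Let $f_j$ generate $\cR_0$. The function $\Phi$ dominates a positive multiple of $\log(1+\sum|f_j|^2)$, up to a constant. Apply the hypothesis on a log resolution of a compactification of $\Spec\cR_0$. It shows that $|g|^{2\theta'}e^{-C\Phi}|\nu|^{2/r}$ is integrable for large $C$.

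Put $\mu=T\wedge(dd^c\Phi)^p$ and $\Lambda=C_1\Phi-\theta'\log|g|^2$, with $C_1$ large. Then $\Lambda$ is an exhaustion of $U^\circ$, and $\Lambda\ge\Phi-C$. Proposition \ref{wronskian} gives $\int e^{-\Lambda}\,d\mu<\infty$. Hence $\mu\{\Lambda<b\}\le Ce^b$.

Let $u=\ord_E$ and $e=\lo_u\Omega$. We may assume $e<0$, so that the centre of $E$ misses $U^\circ$. Choose $h_i\in\cO(U)$ whose ratios embed a smooth projective model containing $E$. Put $\varrho=\log\sum|h_i|^2$, so that $\varrho\le C_2\Lambda+C$. For small $\eps>0$, the set
\[
O_b=\{\Lambda<\eps\varrho+b\}=\{C_1\Phi<\theta'\log|g|^2+\eps\varrho+b\}
\]
is relatively compact in $U^\circ$. The Bedford--Taylor comparison principle holds after multiplication by the closed positive form $T$, with the same proof by Stokes' theorem. It gives
\[
\eps^p\int_{O_b}T\wedge(dd^c\varrho)^p\le C_1^p\mu(O_b)\le Ce^{b/(1-C_2\eps)}.
\]

Let $y=0$ define $E$ near a general point. Since $d\Omega=0$ and $e\ne0$, the leading term of $\Omega$ involves $dy/y$. So $T\wedge(dd^c\varrho)^p$ has density comparable to $|y|^{2e-2}$. The generic Lelong number of $\Phi$ along $E$, as a metric, is the asymptotic order of vanishing of $D$ \cite{Bou04}. Therefore
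\[
\Lambda-\eps\varrho\le(\lambda+C_3\eps)\log|y|^{-2}+C,\qquad\lambda=\theta'u(g)+C_1\Psi(u),
\]
with $C_3>0$. The integral over $O_b$ is thus at least a constant times $\exp(-eb/(\lambda+C_3\eps))$. Letting $b\to\infty$ and then $\eps\to0$ gives $-e\le\lambda$.
\end{proof}

\section{Comparison with log pairs and extraction}\label{s:comp}

\begin{theorem}\label{compare}
Let $R$ be a local domain essentially of finite type over $\C$. Let $\fA=(X,\F,B,t)$ be an lc structure with $X\to\Spec R$ projective and surjective and $L$ ample. We allow $B$ to be non-effective. Let $\cE$ be a finite set of divisors over $X$ containing the components of $B$ with negative coefficient. Fix a resolution $Y\to X$ and $\eps>0$. There is a $\Q$-divisor $\Delta$ with $K_X+\Delta\sim_\Q0$ such that:
\begin{enumerate}
\item $\Delta\ge B$ along each prime divisor at which $B$ is nonnegative;
\item $A_{X,\Delta}(E)\le A(E)/(1-t)$ for $E\in\cE$;
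\item $A_{X,\Delta}\ge A-\eps A_Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: two auxiliary variables.} Choose $r$ with $rL$ very ample and $rt\in\Z$. On $\C(X)(x,z)$ put
\[
\Omega=d(z\omega),\qquad\nu=xz^{rt}(\eta\wedge d\log x\wedge d\log z)^{\otimes r},\qquad\widehat\nu(w)=\tfrac1r\lo_w\nu .
\]
Since $\F$ is integrable, $d\omega=\beta\wedge\omega$ for a one-form $\beta$, so $\Omega$ is decomposable. If $w$ is nonnegative on $R$ and restricts to $u$, Lemma \ref{basic}(2) gives
\begin{equation}\label{key}
\widehat\nu(w)-t\lo_w\Omega\ge A(u)+w(x)/r-u(L).
\end{equation}

Write $u_\zeta$ for the Gauss extension of $u$ giving $(x,z)$ the weights $\zeta$. Let $\mathcal P$ consist of the following valuations.
\begin{itemize}
\item The prime divisors of the torus $\Spec\C(X)[x^{\pm1},z^{\pm1}]$.
\item For each prime divisor $P\subset X$ with coefficient $B_P\ge0$, the extension of $\ord_P$ with $\zeta=(rL_P,N_P)$. Here $\dv\Omega$ has coefficient $0$ and $\frac1r\dv\nu$ has coefficient $-B_P$.
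\item For each $E\in\cE$, the extension of $\ord_E$ with
\[
\zeta=\bigl(r\ord_E(L),\ A(E)/(1-t)-\lo_E\omega\bigr).
\]
Here $\lo\Omega=\widehat\nu=A(E)/(1-t)$.
\end{itemize}
Thus $\dv\nu\le r\dv\Omega$ along every member of $\mathcal P$.

Let $\cR$ be the ring of functions on which all members of $\mathcal P$ are nonnegative. It is bigraded and contains $xH^0(rL)$. Since $L$ is ample, $\cR$ has fraction field $\C(X)(x,z)$, and $(1,0)$ lies in the interior of its cone of weights. Put $\ell=(1/r,t)$. Then $fx^{m/r}z^{mt}\in\cR$ exactly when $\Delta=\frac1m\dv f-K_X$ satisfies (1) and (2). In that case
\begin{equation}\label{disc}
A_{X,\Delta}(u)=\lo_u\eta-u(f)/m .
\end{equation}

\emph{Step 2: removing the poles.} Choose a smooth projective model $W$ of $\C(X)(x,z)$, over a projective model of $\Spec R$, on which every member of $\mathcal P$ is a divisor. Only finitely many divisors of $W_R$ lie outside $\mathcal P$. Let $D$ be the sum of their closures and of the preimage of an ample divisor missing the closed point of $\Spec R$. For a suitable such ample divisor we can choose $\cR_0$ and $g$ as in Section \ref{s:poles}. These hypotheses persist, with the same $g$, when we shrink the base and enlarge $\cR_0$. The rings $\cR_0$ so obtained exhaust $\cR$.

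Call $\theta>0$ \emph{admissible} if, for some such $\cR_0$, we have $\widehat\nu(w)+\theta w(g)\ge0$ whenever $w\ge0$ on $\cR_0$. Large numbers are admissible. We claim that if $\theta$ is admissible, so is every number greater than $t\theta$.

Let $\theta'>\theta$. Since $rL$ is globally generated, $w(x)/r-u(L)\ge-C\Psi(w)$. Theorem \ref{poles} and \eqref{key} therefore give
\[
\widehat\nu(w)+t\theta'w(g)+C\Psi(w)\ge0\qquad\text{when }w\ge0\text{ on }R.
\]
Fix $\eps'>0$. By Lemma \ref{approx} there is $m$ such that $\Psi(w)\le\eps'A_W(w)$ whenever $w\ge0$ on $\cR_1=\cR_0[H^0(mD)]$. If $w\ge0$ on $\cR_0$, then $A_W(w)\le\widehat\nu(w)+C'w(g)$, because $\dv\nu$ misses $U^\circ$. The constants $C,C'$ do not depend on $\eps'$. Hence
\[
\widehat\nu(w)+(t\theta'+CC'\eps')w(g)\ge0\qquad\text{when }w\ge0\text{ on }R\text{ and on }\cR_1 .
\]
This condition is checked on a log resolution of $\Spec\cR_1$. It therefore holds over a neighbourhood of the closed point of $\Spec R$, which proves the claim.

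As $t<1$, every $\theta>0$ is admissible. Apply Theorem \ref{poles} and \eqref{key} to $w=u_\zeta$. All terms are continuous in $\zeta$, so the resulting inequality holds for $\zeta\in\R^2$. If $u_\zeta\ge0$ on $\cR$, then $\Psi(u_\zeta)=0$. Letting $\theta\to0$ gives
\begin{equation}\label{centred}
\lo_u\eta+\langle\zeta,\ell\rangle\ge A(u)+\zeta_1/r-u(L)\ge A(u).
\end{equation}

\emph{Step 3: convexity.} Take $u$ trivial. By \eqref{centred}, each nonzero $\zeta$ in the dual of the weight cone satisfies $\langle\zeta,\ell\rangle\ge\zeta_1/r>0$. So $\ell$ lies in the interior of the weight cone.

For any $u$ and a rational weight $\lambda$, let $h(\lambda)$ be the infimum of $u(f)/m$ over the elements $fx^iz^j\in\cR$ with $(i,j)=m\lambda$. The function $h$ is convex, homogeneous, and finite on the interior of the cone. Let $-\zeta$ be a supporting linear function at $\ell$. Then $u_\zeta\ge0$ on $\cR$, so \eqref{centred} gives $\lo_u\eta-h(\ell)\ge A(u)$. Now apply Lemma \ref{approx} on $Y$ to the graded linear series of elements of weight $m\ell$. By \eqref{disc}, a general member satisfies (3).
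\end{proof}

If $\fA$ is uniformly klt and $B\ge0$, we may first add a small general ample divisor to $B$. Then $(X,\Delta)$ is klt for small $\eps$, and $X$ is of Fano type over $R$. A \emph{complement} of $X$ will mean an effective $\Delta$ with $(X,\Delta)$ lc and $K_X+\Delta\sim_\Q0$.

\begin{lemma}\label{complement}
Fix $\dim X$ and a finite set $I\subset\Q$. There is $\gamma>0$ with the following property. Let $\fA$ be uniformly klt with $L$ ample over $R$. Let $0\le G\le B$ have coefficients in $I$, and let $E_1,\dots,E_k$ satisfy $A(E_i)\le(1-t)\gamma$. Then the $E_i$ are divisors on a birational model of Fano type over $R$, and are lc places of a complement $\Delta\ge G$.
\end{lemma}

\begin{proof}
Theorem \ref{compare} gives a klt log Fano boundary containing $G$ for which the $E_i$ have log discrepancy at most $\gamma<1$. Extract them on a $\Q$-factorial model $X'$ of Fano type \cite{BCHM10}. Let $\Theta_c$ be the transform of $G$ with the coefficient of each $E_i$ replaced by $c$. Then $\Theta_{1-\gamma}$ is contained in a complement.

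Run a $-(K_{X'}+\Theta_1)$-MMP. For $\gamma$ small, the ACC for lc thresholds shows that the transform of $\Theta_1$ stays lc, and the global ACC excludes a Mori fibre space \cite{HMX14}. So the anti-log canonical divisor becomes semiample. A general complement on the last model pulls back to the required one. This is the argument of \cite[Lemma 3.2]{LXZ22}.
\end{proof}

\section{Inversion of adjunction}\label{s:ioa}

Let $\X\to\Spec R$ be a family over the local ring of a closed point on a smooth curve. Let $\fA_0$ be the structure on the special fibre $X_0$.

\begin{theorem}\label{ioa}
Suppose that $\fA_0$ is klt. Let $D\ge0$ be a $\Q$-Cartier divisor not containing $X_0$. If $\fA_0+D|_{X_0}$ is lc, then $\cA(u)\ge u(D)$ for every valuation $u$ on $\X$.
\end{theorem}

\begin{proof}
\emph{Step 1: a small plt model.} Take a log resolution of $(\X,X_0)$. Let $\Delta$ be the sum of the transform of $X_0$ and the exceptional divisors. Let $H$ be a general ample divisor, with $H\sim-G$ over $\X$ and $G\ge0$. For small $\eps>0$, let $\X'$ be a $\Q$-factorial dlt minimal model of $\Delta+\eps H$ over $\X$ \cite{BCHM10}. We keep the names of the divisors, and write $X_0'$ for the transform of $X_0$.

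Let $E_i$ be the exceptional divisors on $\X'$. Let $K_\F^{\log}$ be the canonical class of $\F\cap T_{\X'}(-\log\Delta)$. Over $\X$,
\[
Z:=\sum\cA(E_i)E_i\sim_\Q(1-t)(K_{\X'}+\Delta)+tK_\F^{\log}+B .
\]
Let $W$ be a general fibre of $E_i$ over its image in $\X$, and $\Gamma\subset W$ a general complete intersection curve. Adjunction gives an lc pair $(W,\Delta_W+\eps H_W)$ with nef log canonical class. By the Campana--P\u aun theorem, its orbifold cotangent bundle is nef on a cover of $\Gamma$ \cite[Theorem 2.1]{CaP15}, \cite{CaP19}. So on $\Gamma$ every quotient of the orbifold cotangent bundle of $(W,\Delta_W)$ has degree at least $-\eps H\cdot\Gamma$.

In codimension two along $E_i$, the pair $(\X',\Delta)$ is a cyclic quotient of a normal crossing pair. On a cover of $\Gamma$, its logarithmic cotangent bundle is an iterated extension of the preceding bundle and trivial bundles. Hence $(K_\F^{\log}+\eps H)\cdot\Gamma\ge0$, and so $(Z-\eps G)\cdot\Gamma\ge0$. Cutting by general hyperplanes down to a surface, the negativity lemma gives $Z\le\eps G$. The resolution has finitely many exceptional divisors, so for small $\eps$ this forces $\cA(E_i)\le0$ for all $i$.

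If some $E_i$ exists, then one meets $X_0'$, because the special fibre is connected. The dlt pair has normal crossings at the generic point of a component $E'$ of the intersection. The function $\cA$ is convex on the corresponding cone and vanishes on $X_0'$. By Lemma \ref{transfer}, $E'$ has log discrepancy at most $\cA(E_i)\le0$ for $\fA_0$, a contradiction. So $\X'\to\X$ is small and $(\X',X_0')$ is plt.

\emph{Step 2: interpolation.} Localise $\X'$ at a point of $X_0'$. Put
\[
A_0=A_{\X',X_0'},\qquad A_1(u)=\cA(u)-u(D),\qquad A_s=(1-s)A_0+sA_1 .
\]
Then $A_s$ is the log discrepancy of a structure with parameter $st$. In the proof of Lemma \ref{basic}(1), take functions whose differentials are independent on $\F$ at the generic point of $X_0'$. This gives $A_1(u)\ge-u(Z')$ for a divisor $Z'$ not containing $X_0'$. As the pair is plt, $A_s\ge0$ for some $s>0$.

Suppose that $A_s\ge0$ for a rational $s\in(0,1)$, and fix a divisor $E$. Apply Theorem \ref{compare} over the local ring, with $\cE=\{X_0',E\}$. The divisors $\Delta-X_0'$, for $\Delta$ satisfying (1) and (2) there, form a graded linear series. Its base ideals satisfy
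\[
u(\fb_\bullet)\le A_0(u)-A_s(u)\ \text{ for all }u,\qquad\ord_E(\fb_\bullet)\ge A_0(E)-\frac{A_s(E)}{1-t}.
\]
Let $\fa_k=\mathcal J(\X',\fb_\bullet^k)$, and let $\mathfrak j$ be the Jacobian ideal of $\X'$. Subadditivity on singular varieties \cite{Tak06} gives $u(\fa_k)\le ku(\fb_\bullet)+u(\mathfrak j)$. In particular $\fa_k$, like $\mathfrak j$, does not vanish on $X_0'$.

Apply these inequalities to the valuations of Lemma \ref{transfer}. Since $\fA_0+D|_{X_0}$ is lc, we get $\frac1ku(\fa_k|_{X_0'})\le(s+C/k)A_{X_0'}(u)$ for every valuation $u$ on $X_0'$. Ordinary inversion of adjunction gives $\frac1k\ord_E(\fa_k)\le(s+C/k)A_0(E)$. Let $k\to\infty$. Then $\ord_E(\fb_\bullet)\le sA_0(E)$, and so
\[
A_s(E)\ge(1-t)(1-s)A_0(E).
\]
This holds for every $E$. Hence $A_{s'}\ge0$ for $s'=s+s(1-t)(1-s)$. Iterating gives $A_1\ge0$.
\end{proof}

Define $S_m$ and $S$ on $\X$ using $R$-bases of $H^0(\X,mL)$. They are the invariants of the filtration induced on the section ring of $X_0$.

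\begin{corollary}\label{relative}
If $\delta(\fA_0)\ge c>0$ and $c'<c$, then $\cA\ge c'S_m$ for large $m$. Hence $\cA\ge cS$. In any family, the condition $\delta\ge c$ is stable under generisation.
\end{corollary}

\begin{proof}
Apply Theorem \ref{ioa} to $c'$ times a basis type divisor. For the last assertion, restrict to a very general curve through the given point and use horizontal valuations after finite base changes.
\end{proof}

\section{Boundedness and openness}\label{s:open}

\begin{proposition}\label{bounded}
Fix $n,d,V$ and $c>0$. Consider the $n$-dimensional polarised varieties $(X,L)$ with $dL$ integral and $L^n=V$. Assume that $X$ carries a Fano structure, with any parameter $t<1$, such that $A\ge cS_L$. Then $rL$ is very ample for some $r=r(n,d,V,c)$, and the $(X,L)$ are bounded.
\end{proposition}

\begin{proof}
Theorem \ref{compare} gives a klt complement with $A_{X,\Delta}\ge\frac c2S_L$. By \cite[Theorem D]{BJ20}, the local volumes of $(X,\Delta)$ are at least $(cn/(2n+2))^nV$. The local index of a $\Q$-Cartier Weil divisor is at most $n^n$ divided by the local volume \cite[Corollary 1.4]{XZ21}. So the index of $L$ is bounded. Effective base point freeness and very ampleness \cite{Kol93} give $r$, and varieties of bounded degree are bounded.
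\end{proof}

The tensors $\sigma$ on a bounded family of polarised varieties are also bounded. So the proposition bounds the foliations and boundaries too.

For $X$ of Fano type, let $\cW(X)$ be the set of valuations that are lc places of complements.

\begin{proposition}\label{reduction}
Let $\fA$ be a Fano structure on a variety of Fano type, and let $0<c\le1$. If $A\ge cS$ on $\cW(X)$, then $\delta(\fA)\ge c$.
\end{proposition}

\begin{proof}
First suppose that $\fA$ is uniformly klt and $\delta(\fA)<c$. Choose $\eps>0$ and $m$ with $S_m\le(1+\eps)S$, and an $m$-basis type divisor $D$ whose lc threshold $\lambda$ satisfies $(1+\eps)\lambda<c$. Fix a rational $b$ with $0<b<1-\lambda$.

Take a rational $\lambda'<\lambda$ close to $\lambda$, and let $A'$ be the log discrepancy of $\fA+\lambda'D$. Choose $E$ with $A'(E)\le2(\lambda-\lambda')\ord_E(D)$. Apply Theorem \ref{compare} to $\fA+\lambda'D+b\Gamma$, with $\Gamma\in|L|_\Q$ general, and subtract $b\Gamma$ from the resulting boundary. We obtain a klt pair with
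\[
K_X+\Delta\sim_\Q-bL,\qquad A_{X,\Delta}\ge A'/2,\qquad A_{X,\Delta}(E)\le A'(E)/(1-t).
\]
The lc threshold $\mu$ of $D$ for $(X,\Delta)$ is at most $2(\lambda-\lambda')/(1-t)<b$. A divisor $E'$ computing it therefore lies in $\cW(X)$. For $\lambda'$ close to $\lambda$,
\[
A(E')\le(\lambda'+2\mu)\ord_{E'}(D)<cS(E'),
\]
a contradiction.

In general, choose a klt complement $\Delta_0$. The function $A_s=(1-s)A_{X,\Delta_0}+sA$ is the log discrepancy of a structure with polarisation $sL$, and $A_s\ge csS$ on $\cW(X)$. By the first case, this inequality holds everywhere whenever $s$ is rational and the structure is uniformly klt. The set of $s\in[0,1]$ for which it holds everywhere is a closed interval $[0,s_0]$. We have $A_{s_0}\ge\eps A_Y$ for some $\eps>0$. By Lemma \ref{basic}(1) such a bound persists near $s_0$. Thus $s_0=1$.
\end{proof}

\begin{lemma}\label{cones}
Consider a family over an irreducible variety whose geometric generic fibre is of Fano type. There are finitely many simplicial cones, each with continuous functions $A$ and $S$, with the following property. For every fibre $X$ over a dense open set, $\cW(X)$ is the union of the rational points of cones of monomial valuations, and the cones that occur, with their functions $A$ and $S$, are exactly the given ones. The same cones can be used for finitely many structures on the family.
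\end{lemma}

\begin{proof}
We follow \cite{BLX22}. Extract $E\in\cW(X)$, run a $-(K+E)$-MMP, and apply boundedness of complements \cite[Theorem 1.7]{Bir19}. This shows that $E$ is an lc place of a member of $\frac1{n_0}|-n_0K_X|$, where $n_0=n_0(n)$. After shrinking the base, these linear systems form a projective bundle. Stratify it so that, after finite covers, there are fibrewise log resolutions. Keep the strata with lc fibres, and shrink the base so that each maps onto it. The lc places form finitely many cones, constant along each stratum.

On such a cone, $A$ is determined by the Newton polyhedra of the coefficients of $\sigma$. These are constant after a further stratification.

For a rational point of a cone, make a toroidal blowup on which it is a divisor $E$. Write the crepant boundary as $\Delta^+-\Delta^-$. For rational $x>0$, general $\Gamma\in|L|_\Q$ and small $\eps>0$,
\[
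K+\Delta^++\eps\Gamma-\eps xE\sim_\Q\eps(L-xE)+\Delta^- .
\]
The divisor $\Delta^-$ is exceptional and does not contain $E$. By the deformation invariance of log canonical volumes \cite[Theorem 1.8]{HMX13}, $\vol(L-xE)$ is constant along the stratum. So is $S(E)$. Continuity of $S$ on cones is proved in \cite{BLX22}.
\end{proof}

\begin{theorem}\label{open}
In a family over a variety, the locus $\{\delta\ge c\}$ is open for $0<c\le1$, and $\delta$ takes finitely many values in $(0,1)$. Part (1) of Theorem \ref{main} holds. Moreover, there is $\gamma_0=\gamma_0(n,p,t,d,V)>0$ such that $\delta>1-\gamma_0$ implies $\delta\ge1$.
\end{theorem}

\begin{proof}
Let the base be irreducible. If some fibre has $\delta>0$, so does the generic fibre by Corollary \ref{relative}, and the latter is of Fano type. By Proposition \ref{reduction} and Lemma \ref{cones}, $\min\{\delta,1\}$ is then constant on a dense open set. Noetherian induction and Corollary \ref{relative} prove the first assertion. Together with Proposition \ref{bounded} for $c=1/2$, this gives $\gamma_0$.

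Fix $r$ divisible by $d$ and by the integer in Proposition \ref{bounded}. The triples $(X,\cL,\sigma)$, with a basis of $H^0(\cL)$, form a scheme of finite type over a Hilbert scheme. By Section \ref{s:fam} and openness, the structures in Theorem \ref{main} form a locally closed subset. Give it the reduced structure and take the quotient by the general linear group. The union over the finitely many Hilbert polynomials is $\M$.
\end{proof}

\section{Valuative criteria of \texorpdfstring{$\Theta$}{Theta}-reductivity and \texorpdfstring{$S$}{S}-completeness}\label{s:crit}

One construction gives both criteria and the optimal degenerations of the next section. Let $R$ be as in \eqref{bases}. If $R=\C$, all terms involving $\pi$ or $X_0$ are omitted.

\begin{proposition}\label{degenerate}
Let $\X\to\Spec R$ be a family whose closed fibre has $\delta\ge c$, where $0<c\le1$. Let $v$ be a $\Z$-valued valuation on $\X$ with $v(\pi)\in\{0,1\}$ and $\cA(v)=cS(v)$. Let $\Sigma$ be the first scheme in \eqref{bases} if $v(\pi)=0$, and the second otherwise. Then $v$ is induced by an equivariant family $\cZ\to\Sigma$ whose fibre $Z_0$ over the origin has $\delta\ge c$. Moreover, $\cZ$ is of klt type.
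\end{proposition}

\begin{proof}
\emph{Step 1: complements.} Let $G\ge0$ be a divisor, possibly zero. Suppose that for all large $m$ there is an $m$-basis type divisor $D_m\ge G$ with $v(D_m)=S_m(v)$. For rational $c'<c$ and $\eps>0$, add $c'D_m+(1-t)(1-\eps)X_0$ to $B$. By Corollary \ref{relative} the result is uniformly klt, with ample polarisation. The log discrepancies of $v$ and $X_0$ tend to $0$ as $m\to\infty$, $c'\to c$ and $\eps\to0$. By Lemma \ref{complement}, $v$ is an lc place of a complement
\begin{equation}\label{withG}
\Delta\ge X_0+c_0G,
\end{equation}
where $c_0\in(0,c)$ is a fixed rational number. Also, $v$ is a divisor on a model of Fano type.

\emph{Step 2: the total space.} Put $a=\cA(v)$. By Step 1, the $\cO(\Sigma)$-algebra
\[
\bigoplus_m\bigoplus_{j\in\Z}\{f\in H^0(\X,mL):v(f)-ma\ge j\}\,s^{-j}
\]
is finitely generated. It is normal. Its degree $m$ part is free, with homogeneous bases $\widehat f_i=f_is^{ma-v(f_i)}$. Here $(f_i)$ is an $R$-basis diagonalising $v$, so its basis type divisor computes $S_m(v)$.

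Let $\cZ$ be the $\Proj$ of this algebra. It is normal and flat over $\Sigma$, and $Z_s$ is a reduced prime divisor inducing $v$. Extend $\F$ and $B$ from $\X\times\Gm$. By the computation of \eqref{order}, the polarisation of $\cZ$ is its anti-adjoint divisor $L_\cZ$.

The product of a complement \eqref{withG} with $(\mathbb A^1,0)$ is lc, and $Z_s$ is an lc place. It is therefore crepant to an lc pair $(\cZ,\partial\cZ+\Delta_\cZ)$, where $\Delta_\cZ$ is the closure of $(\Delta-X_0)\times\Gm$. By \cite[Theorem 4.54]{Kol23}, the fibre $(Z_0,\Delta_\cZ|_{Z_0})$ is semi-log canonical. In particular $Z_0$ is reduced and $S_2$. Also, $\Delta_\cZ$ contains no component and no codimension one singular point of $Z_0$. A convex combination of $\Delta_\cZ+\frac12\partial\cZ$ with the transform of a klt complement of $\X$, with small weight on the latter, shows that $\cZ$ is of klt type.

Suppose that $Z_0$ is not normal. Some nonzero homogeneous section $g$ on $Z_0$ vanishes at a codimension one singular point. Lift it to a homogeneous section $\widehat f$. Choose homogeneous bases on $Z_0$ compatible with the filtration by the powers of $g$, and lift their elements as multiples of the corresponding powers of $\widehat f$. As $g$ is not nilpotent, the resulting divisors satisfy $D_m\ge\eps_0\dv f$ for a fixed $\eps_0>0$. Step 1 with $G=\eps_0\dv f$ contradicts the preceding paragraph. Thus $Z_0$ is normal.

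\emph{Step 3: discrepancies on $\cZ$.} Let $w$ be a valuation on $\cZ$, and $u$ its restriction to $\X$. Put $\kappa=aw(s)+w(L_\cZ)-u(L)$. For $f\in H^0(\X,mL)$, the definitions and Lemma \ref{basic}(2) give
\[
\frac{w(\widehat f)}m=\kappa+\frac{u(f)}m-w(s)\frac{v(f)}m,\qquad\cA_\cZ(w)\ge\kappa+\cA(u)-aw(s).
\]
Taking $f$ general shows that $\kappa\ge0$. The homogeneous sections, filtered by $w$, induce a nonnegative multiplicative filtration on the section ring of $Z_0$. Let $S'(w)$ be its $S$-invariant. The first formula gives $S'(w)\le\kappa+S(u)-w(s)S(v)$; in particular the filtration is linearly bounded. Since $\cA(u)\ge cS(u)$ and $a=cS(v)$, the second formula gives
\begin{equation}\label{onZ}
\cA_\cZ(w)\ge cS'(w).
\end{equation}

\emph{Step 4: the central fibre.} The tensor $\sigma$ has no poles on $\cZ$. By \eqref{onZ} for the order of vanishing along $Z_0$, it does not vanish on $Z_0$. So $\cZ$ is a family. Let $\fA'$ be the structure on $Z_0$, and fix a rational $c'<c$. By \eqref{onZ}, the uniform bound $S_m\le(1+\eps)S$ and Lemma \ref{transfer}, $\fA'+c'D$ is lc for every homogeneous $m$-basis type divisor $D$ with $m$ large.

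Some such $D$ contains the singular loci of $Z_0$ and its foliation, and the boundary. Outside these loci the log discrepancy is at least $(1-t)$ times the ordinary one. So $\fA'$ is klt.

For any valuation $u$ on $Z_0$, choose a basis compatible with both $u$ and the weight filtration \cite[Lemma 3.1]{AZ22}. Under $\Gm$, its divisor $D$ degenerates to a homogeneous basis type divisor. By Theorem \ref{ioa}, $\fA'+c'D$ is lc. So $u$ has log discrepancy at least $c'S_m(u)$, and $\delta(\fA')\ge c$.
\end{proof}

\begin{theorem}\label{criteria}
The stack $\M$ is $\Theta$-reductive and $S$-complete. It has a separated good moduli space $M$, whose closed points are the K-polystable structures.
\end{theorem}

\begin{proof}
By \cite[Theorems A and 5.4]{AHLH23}, it suffices to check the two criteria for DVRs essentially of finite type. They may be checked after extending the DVR. After enlarging the ground field, we may thus assume that $R$ is as in \eqref{bases}. An equivariant family over $\Sigma\setminus\{0\}$ gives a family $\X$ over $R$ and a valuation $v$. If $v$ is trivial, the extension is a product. Otherwise we claim that $\cA(v)=S(v)$.

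For $\Theta_R$, this is the vanishing of $\Fut$ for the degeneration of the generic fibre. For $\mathrm{ST}_R$, $v$ is the special fibre of a second family $\X'$. By \eqref{order},
\[
H^0(\X',mL')=\{f:v(f)\ge m\cA(v)\}.
\]
Diagonalise this lattice and $H^0(\X,mL)$ simultaneously. We see that $\cA(v)-S(v)$ changes sign when the two families are interchanged. Both values are nonnegative by Corollary \ref{relative}, which proves the claim.

Proposition \ref{degenerate} with $c=1$ now gives a family with K-semistable fibres. By \eqref{order} it extends the given one. The divisor $rL_\cZ$ is integral and $\Q$-Cartier on a variety of klt type, so its sheaf is Cohen--Macaulay \cite[Corollary 5.25]{KM98}. Its restriction to $Z_0$ is therefore the invertible sheaf $\cO(rL_{Z_0})$, and it is itself invertible. The extension is thus a map to $\M$. It is unique because the diagonal is affine and the origin has codimension two.

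Finally, every specialisation to a closed point of $\M$ is realised by a map from $\Theta$ \cite[Lemma 3.24]{AHLH23}. So the closed points are exactly the K-polystable structures.
\end{proof}

\section{Properness}\label{s:proper}

\subsection{Optimal degenerations}
We use the following result of Liu, Xu and Zhuang \cite[Section 4]{LXZ22}. Let $(X,\Delta)$ be log Fano and $v$ a quasi-monomial valuation. Suppose that, for each effective divisor $H$, $v$ is an lc place of a complement containing $\Delta+\gamma H$ for some $\gamma>0$. Then $v$ is a monomial lc place of a special complement, and its associated graded ring is finitely generated. Moreover, $S$ is linear near $v$ in the smallest rational cone of monomial valuations containing $v$.

\begin{theorem}\label{optimal}
If $0<\delta(\fA)<1$, then $\delta(\fA)$ is computed by a divisor. This divisor induces a special degeneration with $\Fut<0$ whose central fibre has $\delta\ge\delta(\fA)$.
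\end{theorem}

\begin{proof}
Write $\delta=\delta(\fA)$. By Proposition \ref{reduction}, Lemma \ref{cones} and compactness, some quasi-monomial $v$ satisfies $A(v)=\delta S(v)$. Fix a klt complement $\Delta_0$. Choose a log resolution $\varphi\colon Y\to(X,\Delta_0)$ on which $v$ is monomial, with rationally independent weights along divisors $E_1,\dots,E_k$. We may assume that the $E_j$, the exceptional divisors and the transform of $\Delta_0$ have simple normal crossings, and that all intersections of the $E_j$ are irreducible. Let $\Xi$ be the cone spanned by the $E_j$. Choose an ample $\Q$-divisor $H_0\ge0$ on $Y$ with $v(H_0)=0$, and $G\in|L|_\Q$ with $\varphi^*G\ge H_0$.

Fix a rational $b$ with $0<b<\delta/(n+1)$. For $c'<\delta$ close to $\delta$ and $m$ large, a basis type divisor $D_m$ compatible with $v$ and $G$ satisfies $c'D_m\ge bG$. The structure $\fA+c'D_m$ is uniformly klt, and its log discrepancy at $v$ can be made arbitrarily small.

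The functions $w\mapsto w(D_m)$ are concave and uniformly bounded near $v$ in $\Xi$, hence uniformly Lipschitz there. By Diophantine approximation \cite[Lemma 2.7]{LX18}, $v$ lies in a cone spanned by integral points that are arbitrarily close to multiples of $v$. Choose these points first, and then $c'$ and $m$. Their log discrepancies are then as small as we wish. By Lemma \ref{complement} they are lc places of a complement $\Delta_1\ge bG$. By convexity, so is $v$.

For small rational $\eps>0$, put $\Delta=(1-\eps)(\Delta_1-bG)+\eps\Delta_0$. The pair $(X,\Delta)$ is klt and $-(K_X+\Delta)\sim_\Q(1-\eps)bL$. We check the criterion above. Put $a_j=A_{X,\Delta_0}(E_j)$. The function
\[
\Lambda(u)=A_{X,\Delta_0}(u)-\sum a_ju(E_j)
\]
is the log discrepancy of a log smooth sub-lc pair, and it vanishes exactly on $\Xi$.

Let $H\ge0$ be a divisor on $Y$. Let $H'=\sum h_jE_j$ be the monomial in a local equation of $H$ that computes $v(H)$. Then $u(H)\le u(H')$ on $\Xi$. A log resolution of $H$ shows that $u(H-H')\le C\Lambda(u)$ for all $u$. For $0<\gamma\ll\eps$, take a general $\Q$-divisor $H_1$ in the ample class
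\[
(1-\eps)bH_0-\eps\sum a_jE_j-\gamma(H-H').
\]
The effective divisor $(1-\eps)b(\varphi^*G-H_0)+H_1+\eps\sum a_jE_j+\gamma(H-H')$ is the pullback of some $\Gamma\sim_\Q-(K_X+\Delta)$ with $\Gamma\ge\gamma\varphi_*H$. We have
\[
A_{X,\Delta+\Gamma}(u)=(1-\eps)\bigl(A_{X,\Delta_1}(u)+bu(H_0)\bigr)+\eps\Lambda(u)-\gamma u(H-H')-u(H_1).
\]
This is nonnegative and vanishes at $v$, as required.

So $S$ is linear near $v$ in $\Xi$. The same holds for $A$, by rational independence. Hence $A-\delta S$ vanishes near $v$. Apply Proposition \ref{degenerate} to a nearby rational point.
\end{proof}

\subsection{Semistable reduction}

\begin{theorem}\label{proper}
The space $M$ is proper.
\end{theorem}

\begin{proof}
Let $\fA$ be a K-semistable structure over the fraction field $K$ of the local ring of a curve. We pass to finite extensions of $K$ freely. A \emph{model} is a family over the DVR extending $\fA$. We must find a model with K-semistable special fibre.

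\emph{Step 1: a path from a log Fano pair.} Apply Theorem \ref{compare} to $\fA+\frac14\Gamma$, for general $\Gamma\in|L|_\Q$, and subtract $\frac14\Gamma$. This gives $\Delta$ with $K_X+\Delta\sim_\Q-L/4$ and $A_{X,\Delta}\ge A/2$. So $(X,\Delta)$ is a K-semistable log Fano pair. For rational $s\in[0,1]$, the structure
\[
\fA_s=(X,\F,(1-s)\Delta+sB,st)
\]
is K-semistable, with polarisation $\ell_sL$, where $\ell_s=(1+3s)/4$. Enlarge $d$ so that $d\Delta$ is integral. The special fibre of a model carries data $y=(X_y,\F_y,B_y,\Delta_y)$ of the same kind, and hence structures $\fA_{y,s}$.

For any such $y$ with $X_y$ of Fano type, let $f_y(s)$ be the infimum of $A_{y,s}/(\ell_sS_L)$ on $\cW(X_y)$, truncated to $[0,1]$. It is continuous by Lemma \ref{cones}. For rational $s$ it is the truncation of $\delta(\fA_{y,s})$, by Proposition \ref{reduction}. The $y$ with $\max f_y>1/2$ are bounded by Proposition \ref{bounded}. As in Theorem \ref{open}, they give only finitely many functions $f_y$.

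By properness for log Fano pairs \cite[Theorem 1.3]{LXZ22}, some model has $f_y(0)=1$. So there is a largest $s_0$ for which some model has $f_y(s_0)=1$. Suppose that $s_0<1$.

\emph{Step 2: the wall.} Let $y$ be the special fibre of any model with $f_y(s_0)=1$. Take a rational $s$ slightly larger than $s_0$. Then $f_y(s)<1$, and Theorem \ref{optimal} gives a special degeneration of $y$ to some $y'$ with $f_{y'}(s)\ge f_y(s)$. By finiteness and continuity, $f_{y'}(s_0)=1$ if $s$ is close enough to $s_0$.

The Futaki invariant $\Fut_{s'}$ of this degeneration, for the structure with parameter $s'$, is affine in $s'$ with rational coefficients. It is negative at $s$. Apply the bound $\delta\ge f_{y'}(s')$ to the two product degenerations of $y'$, and let $s'\to s_0$. This gives $\Fut_{s_0}=0$. Hence $s_0$ is rational and $\Fut_1<0$.

\emph{Step 3: crossing the wall.} Let $\M'$ be the K-moduli stack containing $\fA_{s_0}$. Choose $r$ so that $\cO(rL)$ is a power of its polarisation. Let $\mathcal V\to\M'$ be the affine morphism parametrising, in addition, an arbitrary homomorphism of the type in Definition \ref{family} for the parameter $t$. The stack $\mathcal V$ has a good moduli space, given over that of $\M'$ by a finitely generated graded algebra of invariants \cite{Alp13}. The tensor $\sigma$ of $\fA$ defines a $K$-point of $\mathcal V$.

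Consider a special degeneration within $\M'$, so that $\Fut_{s_0}=0$. By \eqref{order}, the constant extension of $\sigma$ has order $-r\Fut_1$ along the central fibre. So by \cite[Lemma 3.24]{AHLH23}, all invariants of positive degree vanish at $\sigma$ exactly when some such degeneration has $\Fut_1<0$.

This does not happen over $\overline K$, since $\fA$ is K-semistable. Multiply $\sigma$ by a rational power of $\pi$ so that the generating invariants of positive degree are integral and one is a unit. This gives a point of the good moduli space over the DVR. After a finite extension it lifts to $\mathcal V$, with the given generic point \cite[Theorem A.8]{AHLH23}. We obtain a model with $f_y(s_0)=1$ whose special fibre has no degeneration in $\M'$ with $\Fut_1<0$. This contradicts Step 2. Thus $s_0=1$.
\end{proof}

\section{Projectivity}\label{s:proj}

The CM line bundle $\lambda$ on $\M$ is the inverse of the Deligne pairing of $n+1$ copies of $\cL$. Its weights are multiples of Futaki invariants, so they vanish. A power of $\lambda$ therefore descends to $M$ \cite[Theorem 10.3]{Alp13}.

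Let $\varphi\colon\X\to C$ be a family over a smooth projective curve, with fibre class $F$. Put
\[
\cE_m=\varphi_*\cO(mL),\qquad h=-\frac{L^{n+1}}{(n+1)\,L^n\cdot F}.
\]
For a family in $\M$, the number $h$ is a fixed positive multiple of $\deg\lambda$. The slope $\mu(\cE_m)/m$ tends to $-h$. After a finite base change, we divide all degrees by the degree of the cover.

We use two standard facts. The Harder--Narasimhan filtrations of the $\cE_m$ are multiplicative. The part of slope at least $\mu$ is globally generated after a twist of degree $-\mu+O(1)$.

\begin{lemma}\label{global}
Let $D\ge0$ be $\Q$-Cartier and $\Q$-linearly equivalent over $C$ to $cL$, with $c<1$. Suppose that $\fA+D$ is uniformly klt on the generic fibre, with log discrepancy $A'$, and that $L-D+aF$ is ample, where $a\in\Q$. After a finite base change there is $\Delta\ge0$ with
\[
K_{\X/C}+\Delta\sim_\Q\varphi^*(\text{a divisor of degree }a/(1-t))
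\]
and $A_{\X,\Delta}\ge A'/2$ on the generic fibre. In particular $a\ge0$.
\end{lemma}

\begin{proof}
Add a general divisor to $D$ so that the generic fibre becomes K-semistable. By Theorem \ref{proper}, after a base change it extends to a family over $C$ with K-semistable fibres. By Theorem \ref{ioa}, that family is lc with $(1-t)$ times any set of fibres added. It agrees with $\X$ outside finitely many points. Over those points the log discrepancies differ by a bounded multiple of the fibre.

Hence $(\X,\F,B+D+(1-t)\varphi^*\Xi,t)$ is lc for any $\Q$-divisor $\Xi$ with coefficients at most $1$ and sufficiently negative at those points. Choose $\Xi$ with $\deg(K_C+\Xi)=-a/(1-t)$. The anti-adjoint divisor is then numerically $L-D+aF$.

Apply Theorem \ref{compare} over $\C$, with $\cE$ the set of fibres over $\Supp\Xi$. The resulting divisor is at least $\varphi^*\Xi$. Subtracting $\varphi^*\Xi$ gives $\Delta$. Finally, $a\ge0$ by the canonical bundle formula \cite{Amb04}.
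\end{proof}

\begin{lemma}\label{nef}
If the generic fibre is K-semistable, then $h\ge0$.
\end{lemma}

\begin{proof}
A basis compatible with the Harder--Narasimhan filtration gives an effective divisor $D_m\equiv L+(h+o(1))F$, of basis type on the generic fibre. Choose $b$ with $L+bF$ ample. For $c<1$, apply Lemma \ref{global} to $cD_m$ and let $m\to\infty$. This gives $ch+(1-c)b\ge0$. Let $c\to1$.
\end{proof}

\begin{lemma}\label{torus}
There is a rational $\beta=\beta(n,p,t,d,V)>0$ with the following property. Let $\fA\in\M$ be K-polystable, $\TT\subset\Aut(\fA)$ a maximal torus, and $0\ne f\in H^0(mL)^\TT$. Then $\fA+\frac\beta m\dv f$ is K-semistable.
\end{lemma}

\begin{proof}
Take $(n+1)\beta<\min\{\gamma_0,1\}$, with $\gamma_0$ as in Theorem \ref{open}. The log discrepancy of the new structure is at least $(1-(n+1)\beta)S_L$. If it is not K-semistable, take the degeneration of Theorem \ref{optimal}, with valuation $v$. The same bound holds on the central fibre. So the limit of $\fA$ has $\delta>1-\gamma_0$ and is K-semistable.

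By polystability, the degeneration of $\fA$ is induced by a one-parameter subgroup, and $A(v)=S_L(v)$. Negativity of the Futaki invariant of the new structure now says that $v(f)>mA(v)$. By \eqref{order}, this subgroup contracts $f$ to $0$. But $\Aut(\fA)$ is reductive, and a vector fixed by a maximal torus has closed orbit \cite{Lun75}. This is a contradiction.
\end{proof}

\begin{proposition}\label{slopes}
There are constants $b_m$, depending only on $m\in r\Z_{>0}$ and on $\M$, with the following property. Let $C\to\M$ have K-polystable geometric generic fibre, and let $\eps>0$. After a finite base change, there is a family in $\M$ with the same generic fibre for which all Harder--Narasimhan slopes of $\cE_m$ have absolute value at most $b_m(h+\eps)$.
\end{proposition}

\begin{proof}
Since $\lambda$ descends to the separated space $M$, the number $h$ depends only on the generic fibre.

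\emph{Upper bound.} We may assume that a maximal torus $\TT$ of the generic fibre acts on the family. Indeed, at the finitely many points where it does not, apply $\Theta$-reductivity to the product degeneration of a one-parameter subgroup, and replace the family by its restriction to $s=0$. This is compatible with the actions already extended, so we can treat the factors of $\TT$ in turn.

Write $\cE_m=\bigoplus\cE_{m,\alpha}$ for the weight decomposition, and $\mu(m,\alpha)$ for the maximal slope of $\cE_{m,\alpha}$. This function is superadditive. Put $\mu_0=\sup_m\mu(m,0)/m$. There are invariant sections whose normalised horizontal divisors satisfy $D\equiv L-\mu F$, with $\mu\ge\mu_0-o(1)$. By Lemmas \ref{torus} and \ref{nef} for the boundary $B+\beta D$, we have $(1-\beta)h-\beta\mu_0\ge0$.

The weight polytope has barycentre $0$, so $0$ is an interior point. Take a supporting affine function at $0$ for the concave envelope of $\mu(m,\alpha)/m$, and approximate it rationally. We obtain a rational coweight $\zeta$ with
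\[
\mu(m,\alpha)\le m(h/\beta+\eps)+\langle\alpha,\zeta\rangle .
\]
As in \cite{XZ20}, make a base change and twist the family by a $\TT$-torsor, so that the slopes of $\cE_{m,\alpha}$ drop by $\langle\alpha,\zeta\rangle$. Now $\mu_{\max}(\cE_m)\le m(h/\beta+\eps)$ for all $m$.

\emph{Lower bound.} Fix $m$, and put $\kappa=(16m(n+1))^{-n}$ and $x=(h+h/\beta+\eps)/\kappa$. On the generic fibre, consider the graded linear series formed by the parts of $\cE_k$ of slope at least $-kx$. By Markov's inequality, its volume is at least $(1-\kappa)V$.

Let $\fb_\bullet$ be its base ideals, and put $y=u(\fb_\bullet)$ for a valuation $u$. A homothety of the Okounkov body of a flag starting with $u$ gives
\[
(1-\kappa)V\le\vol(L-yu)\le\bigl(1-(y/\tau(u))^n\bigr)V .
\]
Hence $y\le\kappa^{1/n}\tau(u)\le A(u)/16m$. By Lemma \ref{approx}, there is an effective $D\equiv L+x'F$ with $x'\le2x$ and $u(D)\le A(u)/8m$ on the generic fibre.

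Choose $b$ with $L+bF$ ample. Apply Lemma \ref{global} to $(1-\eps')D$, with $a=(1-\eps')x'+\eps'b$ and $\eps'>0$ small. The pair $(\X,\Delta+(m-\eps')D)$ is klt on the generic fibre, and
\[
mL+eF-\bigl(K_{\X/C}+\Delta+(m-\eps')D\bigr)\equiv\eps'(L+bF),\qquad e=\frac a{1-t}+(m-\eps')x'+\eps'b .
\]
After a base change $eF$ is integral. The direct image of $mL+eF$ is then nef, by the semipositivity theorem \cite[Proposition 6.3]{CoP21}. Letting $\eps'\to0$ gives $\mu_{\min}(\cE_m)\ge-2x(m+1/(1-t))$.
\end{proof}

\begin{theorem}\label{ample}
The $\Q$-line bundle $\lambda$ is ample on $M$.
\end{theorem}

\begin{proof}
Every curve in $M$ lifts to $\M$ after a finite cover, so $\lambda$ is nef by Lemma \ref{nef}. By the Nakai--Moishezon criterion \cite[Theorem 3.11]{Kol90}, it suffices to prove bigness on each irreducible closed subspace $W$ of positive dimension. We adapt Koll\'ar's ampleness lemma.

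Put $U=H^0(X,\cL)$. Enlarge $r$ so that all members of $\M$ are projectively normal, and choose $k$ such that they are cut out in degree $k$. Evaluation of $\sigma$ on Jacobians of sections gives a linear map
\[
\Sym^{rt}(\wedge^{p+1}U)\otimes(\wedge^{n+1}U)^{\otimes r(1-t)}\longrightarrow H^0(\cL^e),
\]
where $e=rt(p+1)+r(1-t)(n+1)-1$. This map determines $\sigma$. Combine it with the surjections from $\Sym^kU$ and $\Sym^eU$. We obtain a quotient
\[
P(U)\longrightarrow H^0(\cL^k)\oplus H^0(\cL^e)
\]
of a polynomial representation of $\mathrm{GL}(U)$. Its orbit in the Grassmannian determines the structure.

Let $Z$ be the closure in this Grassmannian of an irreducible invariant set of K-polystable points dominating $W$. Choose rational functions $g_0=1,g_1,\dots,g_l$ that embed a smooth projective model $W'\to W$, with hyperplane class $H$. They pull back to invariant rational functions on $Z$. For large $j$, the sections $f\in H^0(Z,\cO(j))$ for which all $g_if$ are regular form a nonzero representation $J$. It is a summand of a polynomial representation.

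Let $C\to W'$ be a curve meeting a suitable dense open set, and lift it to a family as in Proposition \ref{slopes}. Let $\mathcal J$ be the bundle associated with $J$ and $\cE_r$. Evaluation gives a nonzero map
\[
\mathcal J\longrightarrow\det(\cE_{rk}\oplus\cE_{re})^{\otimes j}.
\]
It stays regular after multiplication by each $g_i$, so it vanishes on a divisor of degree $H\cdot C$. Thus
\[
H\cdot C\le j\deg(\cE_{rk}\oplus\cE_{re})-\mu_{\min}(\mathcal J)\le b(h+\eps),
\]
where $b$ does not depend on $C$ or $\eps$. So $b'\lambda-H$ is nonnegative on all such curves, for a constant $b'$. It is pseudoeffective by \cite{BDPP13}, and $\lambda$ is big on $W$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Two examples}\label{s:ex}

Both examples are foliations on $X=\PP^2$. Let $\Delta=\{xyz=0\}$. If $\alpha\ne0$ is a torus invariant one-form, its product with another such form is the invariant two-form. Hence
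\begin{equation}\label{toric}
\lo_u\alpha\le A_{X,\Delta}(u)\qquad\text{for all }u.
\end{equation}

\begin{example}[Transcendental leaves]\label{ex1}
For $a\ne0,-1$, let $\F_a$ be defined by
\[
xyz\bigl(d\log(x/z)+a\,d\log(y/z)\bigr).
\]
Let $0<t<1$ and $B=0$. Then $L=-(1-t)K_X$, and \eqref{toric} gives $A\ge(1-t)A_X\ge S$. All these structures are K-semistable and have the same volume. But $\F_a$ is algebraically integrable exactly when $a\in\Q$, and $\Q$ is not constructible in the $a$-line. So the algebraically integrable structures cannot be the image in $\M$ of a stack of finite type.
\end{example}

\begin{example}[Boundaries]\label{ex2}
Let $0<t<1/2$ and $R=\C[a]_{(a)}$. Over $\Spec R[s]$ put
\[
f=x^2z+axy^2+sy^3,\qquad g=y^2z+axz^2+s^2z^3,\qquad\omega=f\,dg-g\,df .
\]
The form $\omega$ is invariant when $(x,y,z,s)$ have weights $(1,0,-1,1)$. It defines a family over $\Theta_R$ with $L=\cO(3-6t)$ and algebraically integrable fibres. At the origin,
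\[
\omega=2x^2y^2z^2\,d\log(y/x)=2xyz^2(x\,dy-y\,dx).
\]
There \eqref{toric} gives $A\ge(1-t)A_{X,c\Delta}$, with $c=t/(1-t)<1$. The pair $(X,c\Delta)$ is K-semistable, and $L=-(1-t)(K_X+c\Delta)$. So this fibre is K-semistable. By Theorem \ref{open} and equivariance, all fibres are K-semistable.

The divisorial zeros of $\omega$ lie on fixed components of the pencil or on multiple components of its members. There are none for $s=0$, $a\ne0$, where the pencil is spanned by $x(xz+ay^2)$ and $z(y^2+axz)$. There are none for $a=0$, $s\ne0$, where it is spanned by $x^2z+sy^3$ and $z(y^2+s^2z^2)$. By equivariance, every fibre other than the origin has $B=0$.

The fibre at the origin is a pencil of lines with boundary $t\dv(xyz^2)$. The polarised extension and its saturated foliation are unique, and the pencil of lines without boundary has $L=\cO(3-2t)$. So this family over $\Theta_R\setminus\{0\}$ has no extension all of whose fibres are structures without boundary, as required in \cite[Definition 3.2]{Pap26b}.
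\end{example}

\end{document}
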